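\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\dist}{\mathrm{dist}}

\title{Complete phase separation in the ground state of a dilute immiscible mixture of Bose gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two species of bosons in 3D with arbitrary masses and fixed repulsive pair potentials of finite range, integrable within each species. We assume that the coupling constants satisfy $g_{AB}^2>g_Ag_B$. We prove that, at every sufficiently small density, the ground state separates completely in the thermodynamic limit. The energy density equals, with no error term, that of two pure gases in different parts of the container. The pressure is the larger of the two pure pressures, and the region where the species meet has volume fraction zero. The main tool is a Neumann localization in which the species to be localized is chosen box by box. We also prove that the Neumann surface energy of a dilute Bose gas is negligible on the scale of the healing length, for unions of boxes of any shape and size.
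\end{abstract}

\section{Introduction}

Two Bose condensates that repel each other strongly enough do not mix. This was predicted from mean-field theory in \cite{HS,Esry,Tim,AC}, and the transition has been observed by tuning a scattering length \cite{PPW}. We derive it from the many-body Hamiltonian.

Consider $N_A$ bosons of type $A$ and $N_B$ bosons of type $B$ in $\Lambda_L=(0,L)^3$, with masses $1/(2\kappa_A)$ and $1/(2\kappa_B)$. The Hamiltonian is
\begin{align}
H={}&-\kappa_A\sum_{i}\Delta_{x_i}+\sum_{i<j}v_A(x_i-x_j)
-\kappa_B\sum_{i}\Delta_{y_i}+\sum_{i<j}v_B(y_i-y_j)\nonumber\\
&+\sum_{i,j}v_{AB}(x_i-y_j),
\end{align}
on $L^2_s(\Lambda_L^{N_A})\otimes L^2_s(\Lambda_L^{N_B})$, with Dirichlet boundary conditions. The energy density and the pressure at zero temperature are
\begin{align}
e(\rho_A,\rho_B)&=\lim_{L\to\infty,\ N_\sigma/L^3\to\rho_\sigma}L^{-3}\inf\mathrm{Spec}\,H,\\
P(\mu_A,\mu_B)&=\sup_{\rho_A,\rho_B\ge0}\big(\mu_A\rho_A+\mu_B\rho_B-e(\rho_A,\rho_B)\big).
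\end{align}
We write $e_\sigma$ and $P_\sigma$, $\sigma\in\{A,B\}$, for the same quantities for a pure gas.

Mean-field theory replaces $e$ by $\frac12(g_A\rho_A^2+2g_{AB}\rho_A\rho_B+g_B\rho_B^2)$, where the coupling constants are proportional to the scattering lengths. If $g_{AB}^2>g_Ag_B$, this function is not convex, and one expects two coexisting \emph{pure} phases:
\begin{equation}\label{eq:conj}
e(\rho_A,\rho_B)=\min_{0<t<1}\Big\{t\,e_A\Big(\frac{\rho_A}{t}\Big)+(1-t)\,e_B\Big(\frac{\rho_B}{1-t}\Big)\Big\}.
\end{equation}
We prove that \eqref{eq:conj} holds exactly, with the true functions $e_A,e_B$, at all small densities.

For one species, the leading order of the energy is due to Dyson \cite{Dy} and to Lieb and Yngvason \cite{LY}. The Lee-Huang-Yang correction was established in \cite{YY,BCS,FS1,FS2}, and recently as an upper bound for hard spheres and general repulsive potentials \cite{BB1,BB2}. For mixtures, the Gross-Pitaevskii limit was derived in \cite{MNO}, and Olivieri \cite{Ol} obtained the second order in the thermodynamic limit. Both papers work in the miscible regime.

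In the immiscible regime, segregation is well understood for minimizers of the Gross-Pitaevskii functional \cite{AR,GM}. Demixing transitions in the continuum are also known for the classical Widom-Rowlinson model \cite{Ru2} and for a quantum version with Boltzmann statistics \cite{CP}. We know of no earlier proof that the criterion $g_{AB}^2>g_Ag_B$ produces a phase transition in a Bose mixture in the thermodynamic limit. An expansion in the density cannot give one, whatever its order. It would not detect a dissolved minority of density $e^{-1/\rho}$, nor would it distinguish a corner of the pressure from a smooth crossover.

Our starting point is the scheme of \cite{Ol}: localize the mixture in Neumann boxes with two chemical potentials, show condensation in each box, and reduce its energy to the quadratic form of the scattering lengths. That scheme makes an error in every box. To reach an identity, we arrange that errors occur only at interfaces and minority particles, where there is energy to pay for them. This takes three steps.
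\begin{itemize}
\item In Section \ref{sec:lower} we scan the boxes in turn and localize only the species that is expected to be absent. The majority species is left uncut inside its own domains. The estimates for single boxes are collected in Section \ref{sec:box}.
\item In Section \ref{sec:minority} we treat the minority particles. The energy of one of them is far smaller than the error in one box. We amplify it by a concavity inequality, which replaces the particle by many copies of itself.
\item In Section \ref{sec:surface} we compare a pure Neumann domain of arbitrary shape with the \emph{exact} bulk energy. The proof uses a c-number substitution near the boundary. It does not require condensation on large scales.
\end{itemize}
The short upper bound is in Section \ref{sec:upper}. The appendices contain the condensation estimate and a trial state.

We do not treat positive temperature, the borderline case $g_{AB}^2=g_Ag_B$, or hard cores within one species.

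\subsection{Assumptions and notation}

We write $v_{\sigma\sigma}=v_\sigma$, $v_{BA}=v_{AB}$, and likewise for $g$. The coupling constants $g_{\sigma\tau}$ and scattering lengths $a_{\sigma\tau}$ are defined by
\begin{equation}\label{eq:g}
g_{\sigma\tau}=4\pi(\kappa_\sigma+\kappa_\tau)a_{\sigma\tau}
=\inf\Big\{\int_{\R^3}(\kappa_\sigma+\kappa_\tau)|\nabla f|^2+v_{\sigma\tau}|f|^2\ \Big|\ f(x)\to1\text{ as }|x|\to\infty\Big\}.
\end{equation}

\begin{assumption}\label{ass}
The potentials $v_A,v_B,v_{AB}$ are measurable, nonnegative, radial and supported in $\{|x|\le R\}$. The potentials $v_A,v_B$ are integrable and not zero almost everywhere, while $v_{AB}$ may take the value $+\infty$. Finally,
\begin{equation}\label{eq:immisc}
\gamma:=\frac{g_{AB}}{\sqrt{g_Ag_B}}>1.
\end{equation}
\end{assumption}

For equal masses, \eqref{eq:immisc} reads $a_{AB}^2>a_Aa_B$.

We use the following standard facts. The limit $e$ exists and is convex, and $-P_\sigma(\mu)$ is the limit of the Dirichlet ground state energy per volume of $H-\mu N_\sigma$ on the Fock space of species $\sigma$ \cite{Ru1}. By \cite{Dy,LY}, see \cite[Chapter 2]{LSSY}, we have $e_\sigma(\rho)=\frac12g_\sigma\rho^2(1+o(1))$ as $\rho\to0$. Hence
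\begin{equation}\label{eq:LY}
P_\sigma(\mu)=\frac{\mu^2}{2g_\sigma}(1+o(1)),\qquad\mu\to0 .
\end{equation}
In particular $P_\sigma$ is continuous, convex and strictly increasing for small $\mu\geq0$.

We call $(\mu_A,\mu_B)$ a \emph{coexistence pair} if $P_A(\mu_A)=P_B(\mu_B)>0$. For such a pair we denote the common value by $P$ and set
\[
\mu=\mu_A,\qquad\bar\rho_\sigma=\mu_\sigma/g_\sigma,\qquad K=H-\mu_AN_A-\mu_BN_B .
\]
By \eqref{eq:LY}, $\mu_B$ is comparable to $\mu$, and $\frac12g_\sigma\bar\rho_\sigma^2=P(1+o(1))$ for both species.

A union of cubes means the interior of the union of their closures. For such a set $X$, we denote by $H_X$ and $K_X$ the operators with Neumann conditions on $X$, understood as quadratic forms. Their ground state energies do not change if Bose symmetry is dropped, because replacing $|\Psi|^2$ by its symmetrization does not raise the energy. Constants $c,C>0$ depend only on the potentials and masses.

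\subsection{Main results}

For a configuration of particles and $D>0$, let $M_D$ be the set of points of $\Lambda_L$ that have both an $A$ particle and a $B$ particle within distance $D$.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass} there are $\mu_0,\rho_0>0$ such that the following holds.
\begin{itemize}
\item[(i)] For $0\le\mu_A,\mu_B\le\mu_0$,
\[
P(\mu_A,\mu_B)=\max\{P_A(\mu_A),P_B(\mu_B)\}.
\]
\item[(ii)] For $\rho_A,\rho_B>0$ with $\rho_A+\rho_B\le\rho_0$, formula \eqref{eq:conj} holds.
\item[(iii)] For such densities, let $\Psi_L$ be normalized states with $N_\sigma/L^3\to\rho_\sigma$ and $L^{-3}\langle H\rangle_{\Psi_L}\to e(\rho_A,\rho_B)$, for instance ground states. Then, for every $D>0$,
\[
\lim_{L\to\infty}L^{-3}\big\langle|M_D|\big\rangle_{\Psi_L}=0 .
\]
\end{itemize}
\end{theorem}

\begin{proof}
We combine Proposition \ref{prop:upper} with Theorem \ref{thm:lower}. The latter gives, for every small coexistence pair and all densities,
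\begin{equation}\label{eq:support}
e(\rho_A,\rho_B)\ge\mu_A\rho_A+\mu_B\rho_B-P .
\end{equation}
\begin{itemize}
\item \emph{Pressure.} The inequality $\ge$ in (i) is clear, and \eqref{eq:support} gives equality at coexistence. In general, raise the chemical potential of the species with the smaller pressure until coexistence is reached. This does not decrease the left side of (i) and does not change the right side.
\item \emph{Energy.} For the pair supplied by Proposition \ref{prop:upper}, the upper bound there matches \eqref{eq:support}. This proves (ii).
\item \emph{Segregation.} For the same pair, $\langle K\rangle_{\Psi_L}=-PL^3+o(L^3)$. Now (iii) follows from \eqref{eq:lower}.\qedhere
\end{itemize}
\end{proof}

\begin{corollary}
At small chemical potentials, the mixture has a first-order transition along the curve $P_A(\mu_A)=P_B(\mu_B)$. Across this curve the densities jump from $(\rho_A^*,0)$ to $(0,\rho_B^*)$, where $\rho_\sigma^*=\bar\rho_\sigma(1+o(1))$.
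\end{corollary}

\begin{proof}
The densities are the subgradients of the pressure. Use (i), and note that by \eqref{eq:LY} and convexity every subgradient of $P_\sigma$ at $\mu_\sigma$ equals $\bar\rho_\sigma(1+o(1))$.
\end{proof}

\begin{remark}[Sharpness]
The threshold $1$ in \eqref{eq:immisc} cannot be lowered. To leading order, the right side of \eqref{eq:conj} is $\frac12(\sqrt{g_A}\rho_A+\sqrt{g_B}\rho_B)^2$. If $\gamma<1$, this is strictly larger than the mean-field energy, which is the true leading order under the hypotheses of \cite{Ol}.
\end{remark}

\begin{remark}[The symmetric case]
If $\kappa_A=\kappa_B$ and $v_A=v_B\le v_{AB}$ pointwise, then \eqref{eq:conj} is elementary. Indeed, $H$ then dominates the Hamiltonian of $N_A+N_B$ particles of one species, whose absolute ground state is bosonic; compare \cite{EL}. Assumption \ref{ass} provides no comparison of this kind.
\end{remark}

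\section{Upper bound}\label{sec:upper}

\begin{proposition}\label{prop:upper}
For every $t\in(0,1)$, $e(\rho_A,\rho_B)$ is at most the expression in braces in \eqref{eq:conj}. If $\rho_A,\rho_B>0$ are small, there are $t\in(0,1)$ and a coexistence pair for which this expression equals $\mu_A\rho_A+\mu_B\rho_B-P$. The pair tends to zero with the densities.
\end{proposition}

\begin{proof}
The first claim is the convexity of $e$. For the second, let $p\mapsto\mu_\sigma(p)$ be the inverse of $P_\sigma$. It is concave and asymptotic to $\sqrt{2g_\sigma p}$. Fix a small $p_0$. The concave function
\[
\rho_A\mu_A(p)+\rho_B\mu_B(p)-p
\]
vanishes at $0$, is positive for small $p>0$, and is negative at $p_0$ if the densities are small enough. It therefore has a maximum at some $p\in(0,p_0)$.

At this point there are supergradients $1/\rho_\sigma^*$ of $\mu_\sigma(\cdot)$ with $\rho_A/\rho_A^*+\rho_B/\rho_B^*=1$. Then $\rho_\sigma^*$ is a subgradient of $P_\sigma$ at $\mu_\sigma(p)$, so that $e_\sigma(\rho_\sigma^*)=\mu_\sigma(p)\rho_\sigma^*-p$. Take $t=\rho_A/\rho_A^*$.
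\end{proof}

\section{Lower bound}\label{sec:lower}

From now on $(\mu_A,\mu_B)$ is a coexistence pair.

\begin{theorem}\label{thm:lower}
If $\mu$ is small enough, then for every $D>0$ there are $C',c'>0$, depending on $\mu$ and $D$, such that
\begin{equation}\label{eq:lower}
\langle K\rangle_\Psi\ge-PL^3-C'L^2+c'\big\langle|M_D|\big\rangle_\Psi
\end{equation}
for all $L\ge1$, all $N_A,N_B$, and all normalized Dirichlet states $\Psi$.
\end{theorem}

We may assume that $v_{AB}$ is bounded. Indeed, truncating it lowers $K$, and by monotone convergence in \eqref{eq:g} a high truncation preserves \eqref{eq:immisc}.

A \emph{cell} is a cube of side
\[
\ell=\delta\mu^{-1/2},
\]
where $\delta$ is a small constant. Halving its sides gives eight \emph{subcells}. If a cube $b$ contains $k_A$ and $k_B$ particles, we set
\[
u=\frac{k_A}{\bar\rho_A|b|},\qquad w=\frac{k_B}{\bar\rho_B|b|}.
\]
A constant $\theta\in(0,\frac1{10})$, independent of $\delta$ and $\mu$, is fixed in Corollary \ref{cor:two}. We define the thresholds
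\[
m_\sigma=\lceil\theta\bar\rho_\sigma\ell^3\rceil ,
\]
and note that $\bar\rho_\sigma\ell^3\to\infty$ as $\mu\to0$.

A cube has \emph{type $A$} if $|u-1|\le\theta/2$ and $w\le\theta/2$. Type $B$ is defined symmetrically. A cell is \emph{$\sigma$-regular} if it and all its subcells have type $\sigma$. It is \emph{irregular} if it is neither $A$-regular nor $B$-regular. For a finite union $X$ of cells of one grid, $\#\partial X$ is the number of its cells that share a face with a cell outside $X$.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We use two estimates proved below. Their constants $c_2,c_3>0$ do not depend on $\delta$, $\varepsilon$ or $\mu$. By Corollary \ref{cor:two}, for a single cell $b$,
\begin{equation}\label{eq:in1}
K_b\ge P\ell^3\big(-1-C\delta^{2/3}+c_3\mathbf 1\{b\text{ irregular}\}\big).
\end{equation}
Next, suppose that the $A$ particles move freely in a union of cells $X$, while each cell $b\subset X$ confines $k_b\le m_B$ particles of type $B$ by Neumann conditions. By Proposition \ref{prop:minority}, the energy of this system is at least
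\begin{equation}\label{eq:in2}
-P|X|-\varepsilon P\ell^3\,\#\partial X+c_2\frac{P\ell^3}{m_B}\sum_bk_b .
\end{equation}
The same holds with $A$ and $B$ exchanged. Here $\varepsilon>0$ is as small as we wish, provided $\mu$ is small depending on $\delta$ and $\varepsilon$.

\emph{Step 1: the scan.} We use the eight grids of cells obtained by shifting $\ell\mathbb Z^3$ by $\tau\in\{0,\ell/2\}^3$. For each $\tau$, choose a cube $\Lambda^\tau\supset\Lambda_L$ made of cells, with $|\Lambda^\tau|\le L^3+C'L^2$. Order its cells along a path in which consecutive cells share a face. We arrange that the first cell lies outside $\Lambda_L$, and extend $\Psi$ by zero.

Given a configuration, we follow the path carrying a \emph{phase}, initially $A$. In each cell we count only the particles of the species different from the current phase. If the count exceeds the threshold of that species, we switch the phase. We then assign the resulting phase to the cell.

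When the scan is complete, we call a cell \emph{cut} if it shares a face with a cell of the other phase, and we count both species in every cut cell. Let $\mathcal C_\tau$ be the set of cut cells, and let $X_\sigma$ be the union of the uncut cells of phase $\sigma$. The following properties are immediate, as are their versions with $A$ and $B$ exchanged.
\begin{itemize}
\item[(a)] A cell in which the phase switches is cut. In particular, every cell with $k_A>m_A$ and $k_B>m_B$ is cut.
\item[(b)] In a cell of $X_A$ only $k_B$ has been counted, and $k_B\le m_B$.
\item[(c)] A cell of phase $A$ has $k_B\le m_B$ or $k_A>m_A$. Hence it is not $B$-regular.
\item[(d)] $\#\partial X_A+\#\partial X_B\le6\,\#\mathcal C_\tau+C'L^2$.
\end{itemize}
We call the $B$ particles in $X_A$ and the $A$ particles in $X_B$ \emph{minority particles}. Let $n_\tau$ be their number, and let $I_\tau$ be the number of irregular cut cells.

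\emph{Step 2: localization.} Partition the configuration space according to the list of counts made in Step 1. Each question is determined by the earlier answers. A given list therefore occurs exactly when the numbers in it have the listed values. These numbers are $k_B(b)$ for the cells of $X_A$, $k_A(b)$ for the cells of $X_B$, and both numbers for the cut cells.

Each part is thus, up to a null set, a disjoint union of product domains. In each product, the minority particles and the particles of the cut cells are confined to their cells. The remaining $\sigma$ particles move freely in $X_\sigma$.

Split the integral defining $\langle K\rangle_\Psi$ over these domains. Drop the interactions between $X_A$, $X_B$ and the individual cut cells, and apply \eqref{eq:in1}, \eqref{eq:in2} and (d). We obtain
\begin{equation}\label{eq:tau}
\langle K\rangle_\Psi\ge-PL^3-C'L^2+P\ell^3\Big\langle c_3I_\tau-(C\delta^{2/3}+6\varepsilon)\,\#\mathcal C_\tau+\frac{c_2\,n_\tau}{\max_\sigma m_\sigma}\Big\rangle_\Psi .
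\end{equation}

\emph{Step 3: counting the cut cells.} We claim that, for every configuration,
\begin{equation}\label{eq:count}
\sum_\tau\#\mathcal C_\tau\le C_0\sum_\tau I_\tau
\end{equation}
with a numerical constant $C_0$.

A cut cell $b$ shares a face with a cut cell $b'$ of the other phase. If one of the two is irregular, we assign $b$ to it. Otherwise, by (c), one is $A$-regular and the other is $B$-regular. Consider then the cell $b''$ of a shifted grid that consists of the four subcells of $b$ and the four subcells of $b'$ along the common face. In $b''$ we have $u,w\ge\frac12(1-\theta/2)>2\theta$. So $b''$ is irregular, and by (a) it is cut in its own grid. We assign $b$ to $b''$.

Each irregular cut cell receives a bounded number of cells, which proves \eqref{eq:count}.

\emph{Step 4: conclusion.} Choose $\delta$ and $\varepsilon$ so that $C\delta^{2/3}+6\varepsilon\le c_3/(2C_0)$, and then take $\mu$ small. Averaging \eqref{eq:tau} over $\tau$ gives
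\[
\langle K\rangle_\Psi\ge-PL^3-C'L^2+c'\langle\#\mathcal C_0+n_0\rangle_\Psi .
\]
Let $x\in M_D$, and join the cells of the two particles near $x$ by a shortest path of cells. If no cell of this path is cut, all of them have the same phase, and one of the two particles is a minority particle. Hence $x$ lies within distance $C(D+\ell)$ of a cut cell or of a minority particle. Therefore $|M_D|\le C(D+\ell)^3(\#\mathcal C_0+n_0)$, and \eqref{eq:lower} follows.
\end{proof}

\section{Energy in a small box}\label{sec:box}

For a cube $b$, let $n_+$ be the number of particles, of either species, outside the constant function on $b$. The next lemma is proved in Appendix \ref{app:cond}. It is an operator version of the condensation estimate in \cite{Ol}, and it requires no miscibility.

\begin{lemma}\label{lem:cond}
There are $c,C,x_0>0$, depending only on $R,\kappa_A,\kappa_B$, with the following property. Let the potentials be nonnegative, radial and of range at most $R$; they may vanish. Let a cube $b$ of side $\ell$ contain $k=k_A+k_B$ particles, and suppose that $kR\le x\ell$ and $R\le x^2\ell$ for some $x\le x_0$. Then
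\begin{equation}\label{eq:cond}
H_b\ge\frac1{2\ell^3}\sum_{\sigma,\tau}g_{\sigma\tau}k_\sigma k_\tau-\frac{C}{\ell^3}\big(x^{1/3}k^2+k\big)+c\,\frac{n_+}{\ell^2}.
\end{equation}
\end{lemma}

In the rest of this section, $\delta$ is smaller than a fixed constant, and $\mu$ is small depending on $\delta$, locally uniformly in $\delta$.

\begin{corollary}\label{cor:one}
For a cube $b$ of side $\ell=\delta\mu^{-1/2}$ and all particle numbers,
\begin{equation}\label{eq:one}
K_b\ge P\ell^3\big(-1-C\delta^{2/3}+cF(u,w)\big)+c\,\frac{n_+}{\ell^2},
\end{equation}
where $F(u,w)=\min\{(u+w-1)^2+uw,\ \delta^{-2}(1+u+w)\}$.
\end{corollary}

\begin{proof}
Put $x=C_1(1+u+w)\delta^2$, with $C_1$ so large that $kR\le x\ell$. The condition $R\le x^2\ell$ holds for small $\mu$. Fix a small constant $x_1\le x_0$.

If $x\le x_1$, Lemma \ref{lem:cond} gives
\[
\frac{K_b-cn_+\ell^{-2}}{P\ell^3}\ge-1+(u+w-1)^2+2(\gamma-1)uw-C(x^{1/3}+o(1))(1+u+w)^2 .
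\]
For $u+w\le3$ the error is at most $C\delta^{2/3}$. For $u+w>3$ it is at most $\frac12(u+w-1)^2$, if $x_1$ is small enough.

If $x>x_1$, then $k\ge k_1:=\lfloor x_2\ell/R\rfloor$ for a small constant $x_2>0$. Divide the particles into groups of size between $k_1/3$ and $k_1$, and drop the interactions between groups. Since $g_A,g_B>0$, Lemma \ref{lem:cond} with $x=x_2$ shows that a group of $k'$ particles has energy at least $ck'^2/\ell^3\ge ck'/\ell^2$. The chemical potentials contribute at most $C\delta^2k/\ell^2$. Thus $K_b\ge ck/\ell^2$. This implies \eqref{eq:one}, because $n_+\le k$ and $k/\ell^2\ge cP\ell^3\delta^{-2}(1+u+w)$.
\end{proof}

\begin{corollary}\label{cor:two}
There are $\theta\in(0,\frac1{10})$ and $c_1,c_3>0$, independent of $\delta$ and $\mu$, such that \eqref{eq:in1} and the following statement hold. If a cell $b$ contains exactly $m_B$ particles of type $B$, and $v_B$ is replaced by zero, then
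\begin{equation}\label{eq:amplified}
K_b\ge P\ell^3(-1+c_1)
\end{equation}
for every $k_A$. The same is true with $A$ and $B$ exchanged.
\end{corollary}

\begin{proof}
We first prove \eqref{eq:amplified}. Here $w=\theta+o(1)$. For $u\le3$, Lemma \ref{lem:cond} with $g_B=0$ gives
\[
\frac{K_b}{P\ell^3}\ge-1+(u+\gamma w-1)^2+2(\gamma-1)w-\gamma^2w^2-C\delta^{2/3}.
\]
This suffices if $\theta\le(\gamma-1)/\gamma^2$. For $u>3$, keep only the chemical potential of the $B$ particles and use \eqref{eq:one} for the $A$ particles. This gives the lower bound $-1-C\delta^{2/3}+4c-2\theta-o(1)$, which suffices if $\theta\le c$. We fix $\theta$ accordingly.

For \eqref{eq:in1}, note that $F$ is bounded below by a positive constant on cubes of neither type. A cell of type $A$ cannot have a subcell of type $B$, and conversely. So if $b$ is irregular, then $b$ or one of its subcells has neither type. Now average \eqref{eq:one} for $b$ with the bound obtained by Neumann localization to the subcells.
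\end{proof}

\section{Energy of the minority particles}\label{sec:minority}

\begin{proposition}\label{prop:minority}
There is $c_2>0$ such that, for small $\delta$ and $\varepsilon$ and for $\mu$ small depending on them, the bound \eqref{eq:in2} holds for every finite union of cells $X$, every $N_A$, and all numbers $0\le k_b\le m_B$. The same is true with $A$ and $B$ exchanged.
\end{proposition}

\begin{proof}
Write $m=m_B$, fix $N_A$, and drop $v_B$. Let $K(k)$ be the resulting operator for the occupation numbers $k=(k_b)$, and let $E(k)$ be its ground state energy. Put $Y_j=\{b:k_b\ge j\}$, so that $k=\sum_{j=1}^m\mathbf 1_{Y_j}$. We claim that
\begin{equation}\label{eq:concave}
E(k)\ge\frac1m\sum_{j=1}^mE(m\mathbf 1_{Y_j}).
\end{equation}

The operator $K(k)$ has compact resolvent and a nonnegative ground state. Hence
\[
E(k)=-\lim_{\beta\to\infty}\beta^{-1}\log\langle1,e^{-\beta K(k)}1\rangle .
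\]
Apply the Trotter formula, separating the bounded potential $v_{AB}$ from the rest. All factors preserve positivity. Given the positions of the $A$ particles at the discrete times, the integrals over the $B$ particles factorize. Each Trotter approximation therefore has the form
\[
\int\prod_bz_b^{\,k_b}\,\dd\nu .
\]
Here $\nu$ is a positive measure on the discrete paths of the $A$ particles, and $z_b\ge0$ is the integral over one $B$ particle in $b$. Neither depends on $k$. By H\"older's inequality,
\[
\int\prod_bz_b^{\,k_b}\,\dd\nu=\int\prod_{j=1}^m\prod_{b\in Y_j}z_b\,\dd\nu\le\prod_{j=1}^m\Big(\int\prod_{b\in Y_j}z_b^{\,m}\,\dd\nu\Big)^{1/m}.
\]
Passing to the limits gives \eqref{eq:concave}.

To estimate $E(m\mathbf 1_Y)$, localize also the $A$ particles in the cells of $Y$, and use \eqref{eq:amplified} there. What remains is a pure $A$ gas in $X\setminus Y$, and $\#\partial(X\setminus Y)\le\#\partial X+6\,\#Y$. Proposition \ref{prop:surface} below gives
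\[
E(m\mathbf 1_Y)\ge-P|X|-\varepsilon P\ell^3\,\#\partial X+(c_1-6\varepsilon)P\ell^3\,\#Y .
\]
Insert this in \eqref{eq:concave} and use $\sum_j\#Y_j=\sum_bk_b$. For $\varepsilon\le c_1/12$ we obtain \eqref{eq:in2} with $c_2=c_1/2$.
\end{proof}

\section{c-number substitution and surface energy}\label{sec:surface}

This section concerns one species only. The essential point of the next bound is that its volume term is exact.

\begin{proposition}\label{prop:surface}
Fix a small $\delta>0$ and any $\varepsilon>0$. If $\mu$ is small enough, then for either pure gas, every finite union of cells $X$ and every particle number,
\[
K_X\ge-P|X|-\varepsilon P\ell^3\,\#\partial X .
\]
\end{proposition}

\subsection{Rescaling and pinned states}

We drop the species index from $\kappa,g,v,\bar\rho$, and set
\[
\xi=(\kappa/\mu_\sigma)^{1/2},\qquad h=(\bar\rho\xi^3)^{-1}=\frac{g}{\kappa\xi}.
\]
Thus $h\to0$ as $\mu\to0$. We measure lengths in units of $\xi$ and energies in units of $\mu_\sigma\bar\rho\xi^3$.

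A Fock vector is a function $\Phi(\eta)$ of finite sets of points $\eta$. We normalize the annihilation operator by $(\psi(x)\Phi)(\eta)=\sqrt h\,\Phi(\eta\cup\{x\})$. The form of $K_Y$ becomes
\begin{equation}\label{eq:form}
\mathcal E_Y(\Phi)=\int_Y\big(\|\nabla\psi(x)\Phi\|^2-\|\psi(x)\Phi\|^2\big)\dd x+\frac12\iint_{Y^2}V(x-y)\|\psi(x)\psi(y)\Phi\|^2\,\dd x\,\dd y .
\end{equation}
The potential $V(x)=g^{-1}\xi^3v(\xi x)$ has $\|V\|_1\le C$ and range $r=R/\xi=O(h)$. Let $E^N(Y)$ be the infimum of \eqref{eq:form} over normalized vectors.

The pressure becomes $P'=\frac12+o(1)$. The side of a cell becomes a number $\lambda\le1$, which has a positive limit as $\mu\to0$. It therefore suffices to prove that, for any $\varepsilon>0$ and small $\mu$,
\begin{equation}\label{eq:goal}
E^N(X)\ge-P'|X|-\varepsilon\,\#\partial X .
\end{equation}

We divide the cells into \emph{small cubes} of side $s=\lambda/M$, where $M$ is a large integer. Constants do not depend on $M$ or $X$. The symbol $o(1)$ refers to $\mu\to0$ at fixed $M$, uniformly in $X$ and in the states. Distances are taken in the maximum norm.

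Let $Y$ be a union of small cubes, and let $z$ be a Lipschitz function with $0\le z\le1/s$. A normalized vector $\Phi\ge0$ on $Y$ is \emph{pinned to $z$} if
\[
\psi(x)\Phi=z(x)\Phi\qquad\text{for almost all }x\in Y\text{ with }\dist(x,Y^c)\le r .
\]
Let $E(Y,z)$ be the infimum of $\mathcal E_Y$ over pinned vectors.

Suppose that $Y$ is divided into pieces $Y_j$. The product of pinned vectors on the pieces is pinned on $Y$. It has no jump when a particle crosses a common face, since near that face it depends on the particle through the factor $z(x)$ on both sides. Particles of different pieces interact only within distance $r$ of the boundaries, where the density is $z^2$. Hence
\begin{equation}\label{eq:glue}
E(Y,z)\le\sum_jE(Y_j,z)+o(1)\sum_j\mathrm{area}(\partial Y_j).
\end{equation}
The next lemma is proved in Appendix \ref{app:trial}.

\begin{lemma}\label{lem:trial}
For a small cube $q$, uniformly in $0\le z\le1/s$ with $|\nabla z|\le Cs^{-2}$,
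\[
E(q,z)\le\int_q\Big(|\nabla z|^2+\tfrac12(z^2-1)^2-\tfrac12\Big)+o(1).
\]
\end{lemma}

\subsection{From Neumann states to pinned states}

\begin{lemma}\label{lem:pin}
For every finite union of cells $X$,
\[
E(X,1)\le E^N(X)+(Cs^{2/3}+o(1))\,\#\partial X .
\]
\end{lemma}

\begin{proof}
Let $\Psi$ be a normalized state on $X$ with finite energy and a fixed number of particles. We keep it far from the boundary and replace it near the boundary.

\emph{Step 1: the excess energy.} For $Y\subset X$, let $\mathfrak e(Y)$ be \eqref{eq:form} evaluated on $\Psi$ with $x\in Y$ and $y\in X$. This set function is additive, and it dominates the expectation of $K_Y$. Define
\[
\ex(Y)=\mathfrak e(Y)+(\tfrac12+C_2s^{2/3})|Y|.
\]
For a cube $q$ containing $N_q$ particles, put $\psi_q=|q|^{-1}\int_q\psi$ and $u_q=hN_q/|q|$. Then $hn_+(q)=\int_q(\psi-\psi_q)^*(\psi-\psi_q)$.

If $C_2$ is large, Corollary \ref{cor:one} gives, for every cube $q\subset X$ of side $s$ or $5s$,
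\begin{equation}\label{eq:ex}
\ex(q)\ge c|q|\langle W(u_q)\rangle_\Psi+cs^{-2}\int_q\|(\psi(x)-\psi_q)\Psi\|^2\,\dd x,
\end{equation}
where $W(u)=\min\{(u-1)^2,s^{-2}(1+u)\}$. In particular, $\ex$ is nonnegative on small cubes. We shall use the elementary inequalities
\begin{equation}\label{eq:W}
\begin{gathered}
(\min\{u,s^{-2}\}-1)^2+s^{-2}u\,\mathbf 1\{u>s^{-2}\}\le CW(u),\\
u+u\min\{u,s^{-2}\}\le C(1+W(u)).
\end{gathered}
\end{equation}
The second one shows that the kinetic and interaction parts of $\mathfrak e(q)$ are at most $C(|q|+\ex(q))$.

\emph{Step 2: c-number substitution.} Let $d(x)=\dist(x,X^c)$. Each small cube of $X$ lies in exactly one of the layers
\[
L_t=\{t\le d\le t+s\},\qquad t\in s\mathbb N_0 .
\]
Fix such a $t\ge3$. Let $D_t$ be the union of the layers with index below $t$, and let $X_t$ be the union of the other layers.

In each small cube $q\subset D_t$, insert the resolution of the identity by coherent states of the mode $\psi_q$, as in \cite{LSY,Ol}. Trace out the other modes of $D_t$. This produces random complex numbers $\zeta=(\zeta_q)$ and conditional states $\Gamma_\zeta$ on $X_t$. Averages of polynomials in $\zeta$ are the expectations in $\Psi$ of the corresponding anti-normally ordered operators. This remains true when they are multiplied by observables of $X_t$. Note that $[\psi_q,\psi_q^*]=h/s^3=:h'$, which is $o(1)$.

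Let $\tilde\zeta_q$ be the projection of $\zeta_q$ onto the disc of radius $1/s$. To each grid vertex with $d\le t+s$, assign the value $\tilde\zeta_q$ of a nearest small cube $q\subset D_t$. Let $z$ be the multilinear interpolation of these values. It is a complex function on $D_t\cup L_t$ with $|z|\le1/s$ and $|\nabla z|\le Cs^{-2}$.

Let $q$ be a small cube in $\{t-1-s\le d\le t+s\}$, and let $\hat q$ be the concentric cube of side $5s$. Then $\hat q$ lies in
\[
S_t=\{t-2\le d\le t+1\},
\]
and $z|_q$ is built from cubes $q',q''\subset\hat q\cap D_t$. Write $\mathcal R=\ex(\hat q)/|q|+o(1)$. Comparing with $\psi_{\hat q}$ and using \eqref{eq:ex} on $\hat q$, we find
\begin{align}
\E|\zeta_{q'}-\zeta_{q''}|^2&\le\|(\psi_{q'}-\psi_{q''})\Psi\|^2+2h'\le Cs^2\mathcal R,\label{eq:z1}\\
\E\int_q\langle(\psi-\zeta_{q'})^*(\psi-\zeta_{q'})\rangle_{\Gamma_\zeta}&=\int_q\|(\psi-\psi_{q'})\Psi\|^2+h'|q|\le Cs^2|q|\mathcal R,\label{eq:z2}
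\end{align}
where the second line is for $q\subset L_t$.

The variable $|\zeta_{q'}|$ has a joint law with $N_{q'}$ and $n_+(q')$. If the constant mode of $q'$ contains $j$ particles, then $|\zeta_{q'}|^2/h'$ has the Gamma distribution with parameter $j+1$. Consequently
\[
\E\big(|\zeta_{q'}|-\sqrt{u_{q'}}\big)^2\le Ch'\big(1+\langle n_+(q')\rangle_\Psi\big)\le Cs^2\mathcal R .
\]
The map $y\mapsto\min\{y^2,s^{-2}\}$ has Lipschitz constant $2/s$. Hence the first inequality of \eqref{eq:W} gives
\begin{equation}\label{eq:z3}
s^{-2}\,\E|\zeta_{q'}-\tilde\zeta_{q'}|^2+\E\big(|\tilde\zeta_{q'}|^2-1\big)^2\le C\mathcal R .
\end{equation}

On $q$, the function $z$ is a convex combination of the values $\tilde\zeta_{q'}$. Its gradient is bounded by $C/s$ times their differences. Also, $\big||z|^2-|\tilde\zeta_{q'}|^2\big|\le2s^{-1}|z-\tilde\zeta_{q'}|$. From \eqref{eq:z1}--\eqref{eq:z3} we obtain
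\begin{align}
\E\sup_q\big(|\nabla z|^2+(|z|^2-1)^2\big)&\le C\mathcal R,\label{eq:z4}\\
s^{-2}\,\E\int_q\langle(\psi-z)^*(\psi-z)\rangle_{\Gamma_\zeta}&\le C|q|\mathcal R\qquad(q\subset L_t).\label{eq:z5}
\end{align}

\emph{Step 3: the inner region.} Choose a function $\chi$ of $d$ with values in $[0,1]$, such that $\chi=0$ for $d\le t+s/2$, $\chi=1$ for $d\ge t+s$, and $|\nabla\chi|\le2/s$. Fock space localization \cite{Le} turns $\Gamma_\zeta$ into a state whose normally ordered correlation functions are those of $\chi\psi$. Apply the Weyl operator that adds $(1-\chi)z$ to the field. The resulting state $\Gamma'_\zeta$ has the normally ordered correlation functions of
\[
\psi'=\chi\psi+(1-\chi)z .
\]
Every vector $\Phi$ in its spectral decomposition satisfies $\psi(x)\Phi=z(x)\Phi$ where $\chi=0$. Thus $|\Phi|$ is pinned to $|z|$, and its energy is no larger than that of $\Phi$. Taking the modulus removes the uncontrolled phase of $z$ at no cost. We conclude that
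\[
E(X_t,|z|)\le\mathcal E_{X_t}(\Gamma'_\zeta).
\]

On $X_{t+s}$ we have $\psi'=\psi$. The terms of the energy supported there contribute at most $\mathfrak e(X_{t+s})$ on average. In $L_t$ we drop the negative term of \eqref{eq:form}, and write
\[
\nabla\psi'=\chi\nabla\psi+(1-\chi)\nabla z+(\psi-z)\nabla\chi .
\]
By Step 1, \eqref{eq:z4} and \eqref{eq:z5}, the average kinetic energy in a cube $q\subset L_t$ is at most $C(|q|+\ex(\hat q))$.

It remains to treat the interaction of pairs with a point in $L_t$. Expand $\psi'(x)\psi'(y)$ and apply the Cauchy-Schwarz inequality. The term with two operators is bounded by the original interaction. The term with none is bounded using $\|V\|_1\le C$ and \eqref{eq:z4}. The mixed terms are bounded by sums of $C|q|\sup_q|z|^2\,u_{q_1}$, with $q\subset L_t$ and $q_1\subset X_t$ equal or adjacent to $q$. Since $|z|\le1/s$,
\[
|z|^2u\le|z|^4+u\min\{u,s^{-2}\},
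\]
so \eqref{eq:z4}, \eqref{eq:W} and \eqref{eq:ex} apply. The cubes $\hat q$ have bounded overlap. Altogether,
\begin{equation}\label{eq:inner}
\E\,E(X_t,|z|)\le\mathfrak e(X_{t+s})+C|L_t|+C\,\ex(S_t).
\end{equation}

\emph{Step 4: the outer region.} Set
\[
\tilde z=1+\min\{1,(d-t+1)_+\}\,(|z|-1).
\]
This function equals $|z|$ on $L_t$, and it equals $1$ for $d\le t-1$. Moreover,
\[
|\nabla\tilde z|^2+(\tilde z^2-1)^2\le C\big(|\nabla z|^2+(|z|^2-1)^2\big).
\]
Lemma \ref{lem:trial} and \eqref{eq:z4} give
\[
\E\sum_{q\subset D_t}E(q,\tilde z)\le-\tfrac12|D_t|+C\,\ex(S_t)+o(1)|D_t| .
\]
Combine this with \eqref{eq:inner} and \eqref{eq:glue}. Use also
\[
\mathfrak e(X_{t+s})=\mathcal E_X(\Psi)-\ex(D_t\cup L_t)+(\tfrac12+C_2s^{2/3})|D_t\cup L_t| .
\]
The result is
\begin{equation}\label{eq:slice}
E(X,1)-\mathcal E_X(\Psi)\le C_3\,\ex(S_t)-\ex(D_t)+C|L_t|+(Cs^{2/3}+o(1))|D_t| .
\end{equation}

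\emph{Step 5: choice of the layer.} We finish with a hole-filling argument, in the spirit of \cite{Wi}. Average \eqref{eq:slice} over $t\in s\mathbb N\cap[3,\infty)$ with probabilities proportional to $e^{-t/T}$, where $T\ge1$. Let $\pi(q)$ be the probability that a small cube $q$ lies in $D_t$. The probability that it lies in $S_t$ is at most $C\pi(q)/T$. The probability that it lies in $L_t$ is at most $Cs\,\pi(q)$.

Take $T$ to be a large constant. Since $\ex(q)\ge0$, the first two terms of \eqref{eq:slice} then have a nonpositive average. The other terms have average at most $(Cs^{2/3}+o(1))\sum_q\pi(q)|q|$. This sum is the average of $|D_t|$, and $|D_t|\le Ct^3\,\#\partial X$. It is therefore at most $C\,\#\partial X$.
\end{proof}

\subsection{Comparison with the bulk energy}

\begin{proof}[Proof of Proposition \ref{prop:surface}]
We first show that every finite union of cells $Y$ satisfies
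\begin{equation}\label{eq:Nupper}
E^N(Y)\le-P'|Y| .
\end{equation}
Extend a Dirichlet state $\Psi$ in $\Lambda_L$ by zero, and define $\mathfrak e$ as above. Then $\mathfrak e(Y+y)\ge E^N(Y)$ for every $y\in\R^3$, and $\mathfrak e(Y+y)=0$ unless $Y+y$ meets $\Lambda_L$. Since $E^N(Y)\le0$,
\[
|Y|\,\mathcal E_{\Lambda_L}(\Psi)=\int_{\R^3}\mathfrak e(Y+y)\,\dd y\ge(L+\mathrm{diam}\,Y)^3E^N(Y).
\]
Minimize over $\Psi$ and let $L\to\infty$ to obtain \eqref{eq:Nupper}.

Now place $X$ well inside a cube made of cells. Repeat this cube $n$ times in each direction to form a cube $\Lambda$, and let $Y$ be the complement in $\Lambda$ of the $n^3$ copies of $X$. Then $\#\partial Y\le6n^3\,\#\partial X+O(n^2)$. Put $\varepsilon'=Cs^{2/3}+o(1)$. By \eqref{eq:glue}, by Lemma \ref{lem:pin} for both $X$ and $Y$, and by \eqref{eq:Nupper},
\[
E(\Lambda,1)\le n^3E^N(X)-P'\big(|\Lambda|-n^3|X|\big)+C\varepsilon'n^3\,\#\partial X+O(n^2).
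\]

Surround $\Lambda$ with one layer of cells, carrying a coherent state whose amplitude decreases from $1$ to $0$. This converts a pinned state into a Dirichlet state at a cost $O(n^2)$. Hence $E(\Lambda,1)\ge-P'|\Lambda|-o(n^3)$ as $n\to\infty$, with $\mu$ and $X$ fixed. Dividing by $n^3$ gives
\[
E^N(X)\ge-P'|X|-C\varepsilon'\,\#\partial X .
\]
Choose $M$ large and then $\mu$ small. This proves \eqref{eq:goal}.
\end{proof}

\appendix

\section{Condensation estimate in a small box}\label{app:cond}

We use Dyson's lemma \cite{Dy} and the Poincar\'e argument of \cite{LS}. As in \cite{LSS}, we treat one particle at a time, with the others held fixed.

\begin{proof}[Proof of Lemma \ref{lem:cond}]
Label all particles $1,\dots,k$, with positions $x_i$ and species $\sigma_i$. We have $H_b=\sum_ih_i$, where
\[
h_i=\kappa_{\sigma_i}\Big(-\Delta_i+\sum_{j\ne i}\frac{v_{\sigma_i\sigma_j}(x_i-x_j)}{\kappa_{\sigma_i}+\kappa_{\sigma_j}}\Big).
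\]
Define $R_1$ by $R_1^3=R\ell^2x^{-1/2}$. For $x_0$ small, the hypotheses imply
\[
R_1\ge2R,\qquad R_1\le x^{1/2}\ell,\qquad kR_1^3\le x^{1/2}\ell^3 .
\]

Fix $i$ and the positions of the other particles. Call $j\ne i$ \emph{isolated} if $x_j$ has distance greater than $R_1$ from $\partial b$, and distance greater than $2R_1$ from all particles other than $i$ and $j$. The balls of radius $R_1$ around the isolated particles are disjoint and contained in $b$. Their union $O$ has volume at most $Cx^{1/2}\ell^3$.

Let $U=3(R_1^3-R^3)^{-1}\mathbf 1\{R\le|\cdot|\le R_1\}$, so that $\int U=4\pi$. Dyson's lemma \cite[Lemma 2.5]{LSSY} states the following. If $v\ge0$ is radial of range at most $R$, and $-\Delta+v$ has scattering length $a$, then
\[
\int_{|y|\le R_1}\big(|\nabla f|^2+v|f|^2\big)\ge a\int U|f|^2 .
\]
Put $\alpha=x^{1/3}$, and apply this in each ball to a fraction $1-\alpha$ of $h_i$:
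\[
\langle f,h_if\rangle\ge\alpha\kappa_{\sigma_i}\int_b|\nabla f|^2+(1-\alpha)\Big(\kappa_{\sigma_i}\int_{b\setminus O}|\nabla f|^2+\int_bW_i|f|^2\Big),
\]
where
\[
W_i=\kappa_{\sigma_i}\sum_{j\text{ isolated}}a_{\sigma_i\sigma_j}U(\cdot-x_j).
\]
Let $Q_i$ be the projection onto the functions orthogonal to the constants. The Sobolev-Poincar\'e and H\"older inequalities give
\[
\|Q_if\|_2^2\le C\|\nabla f\|_{6/5}^2\le C\ell^2\Big(\int_{b\setminus O}|\nabla f|^2+\alpha\int_b|\nabla f|^2\Big).
\]
Therefore $h_i\ge c\ell^{-2}Q_i+c\alpha(-\Delta_i)+(1-\alpha)W_i$.

Let $\overline W_i$ be the mean of $W_i$ over $b$. Since all scattering lengths are at most $R$, we have $\overline W_i\le\|W_i\|_\infty\le Cx^{1/2}\ell^{-2}$. By the Cauchy-Schwarz inequality,
\[
W_i\ge(1-\alpha)\overline W_i(1-Q_i)-\alpha^{-1}\|W_i\|_\infty Q_i\ge(1-\alpha)\overline W_i-Cx^{1/6}\ell^{-2}Q_i .
\]
The last term is absorbed by $c\ell^{-2}Q_i$. With $\mathcal T=-\sum_i\Delta_i$, we obtain
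\begin{equation}\label{eq:A1}
H_b\ge c\frac{n_+}{\ell^2}+c\alpha\mathcal T+(1-2\alpha)\sum_i\overline W_i .
\end{equation}

Let $N'$ be the number of particles within distance $R_1$ of $\partial b$ or within distance $2R_1$ of another particle. By \eqref{eq:g},
\[
\sum_i\overline W_i\ge\frac1{\ell^3}\sum_{i<j}g_{\sigma_i\sigma_j}-\frac{CkR}{\ell^3}N' .
\]
When the other particles are fixed, particle $j$ contributes to $N'$ only on a set of volume at most $Cx^{1/2}\ell^3$. By the H\"older and Sobolev inequalities, the indicator function of this set is at most $C\alpha(1-\ell^2\Delta_j)$. Thus $N'\le C\alpha(k+\ell^2\mathcal T)$, and
\[
\frac{kR}{\ell^3}N'\le\frac{C\alpha k^2}{\ell^3}+C\alpha x\,\mathcal T .
\]
For $x_0$ small, the last term is absorbed in \eqref{eq:A1}. Finally, $\sum_{i<j}g_{\sigma_i\sigma_j}\ge\frac12\sum_{\sigma,\tau}g_{\sigma\tau}k_\sigma k_\tau-Ck$. This proves \eqref{eq:cond}.
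\end{proof}

\section{A pinned trial state}\label{app:trial}

\begin{proof}[Proof of Lemma \ref{lem:trial}]
In this proof $s$ is fixed, and constants may depend on it. Given $\varepsilon>0$, choose $0\le f\le1$, equal to $1$ outside a bounded set and radial, with
\[
\int2\kappa|\nabla f|^2+vf^2\le(1+\varepsilon)g .
\]
One can take the minimizer of \eqref{eq:g}, normalized to $1$ at a large radius and continued by $1$.

Let $0\le\vartheta\le1$ vanish within distance $h^{1/2}$ of $\partial q$ and equal $1$ beyond distance $2h^{1/2}$, with $|\nabla\vartheta|\le Ch^{-1/2}$. Define
\[
J(x,y)=1-\vartheta(x)\vartheta(y)\big(1-f(\xi(x-y))\big),\qquad
\Phi(\eta)=\frac1Z\prod_{x\in\eta}\frac{z(x)}{\sqrt h}\prod_{\{x,y\}\subset\eta}J(x,y),
\]
where $Z$ normalizes $\Phi$. Then
\begin{equation}\label{eq:B1}
(\psi(x)\Phi)(\eta)=z(x)\prod_{y\in\eta}J(x,y)\,\Phi(\eta).
\end{equation}
Since $r=O(h)$, the vector $\Phi$ is pinned to $z$ for small $h$.

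Because $0\le J\le1$, the one-particle and two-particle densities of $\Phi$ are at most $h^{-1}z(x)^2$ and $h^{-2}z(x)^2z(y)^2J(x,y)^2$. Using $h\xi=g/\kappa$, we have, uniformly in $x$,
\[
\frac1h\int\big(1-J^2+|\nabla_xJ|\big)\dd y=o(1),\qquad
\frac1h\int|\nabla_xJ|^2\,\dd y\le\frac\kappa g\int|\nabla f|^2+o(1).
\]
By \eqref{eq:B1}, $\|\psi(x)\Phi\|^2\ge z(x)^2-o(1)$. Moreover,
\[
\|\nabla\psi(x)\Phi\|^2\le\Big\langle\Big(|\nabla z(x)|+z(x)\sum_{y\in\eta}|\nabla_xJ(x,y)|\Big)^2\Big\rangle_\Phi
\le|\nabla z(x)|^2+z(x)^4\,\frac\kappa g\int|\nabla f|^2+o(1).
\]
The region where $\vartheta\ne1$ has volume $o(1)$. Hence the interaction energy is at most $\frac1{2g}\int vf^2\int_qz^4+o(1)$. Adding the three contributions,
\[
\mathcal E_q(\Phi)\le\int_q\Big(|\nabla z|^2-z^2+\frac{1+\varepsilon}2z^4\Big)+o(1).
\]
Since $z\le1/s$ and $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\begin{thebibliography}{99}
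\small
\bibitem{AR} A. Aftalion, J. Royo-Letelier, A minimal interface problem arising from a two component Bose Einstein condensate via $\Gamma$-convergence, Calc. Var. PDE 52 (2015), 165.
\bibitem{AC} P. Ao, S. T. Chui, Binary Bose-Einstein condensate mixtures in weakly and strongly segregated phases, Phys. Rev. A 58 (1998), 4836.
\bibitem{BB1} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein, The Lee-Huang-Yang energy for a dilute gas of hard spheres: an upper bound, arXiv:2603.13084.
\bibitem{BB2} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein, Lee-Huang-Yang energy for dilute Bose gases: an upper bound for general potentials, arXiv:2609.25314.
\bibitem{BCS} G. Basti, S. Cenatiempo, B. Schlein, A new second-order upper bound for the ground state energy of dilute Bose gases, Forum Math. Sigma 9 (2021), e74.
\bibitem{CP} M. Cassandro, P. Picco, Existence of a phase transition in a continuous quantum system, J. Stat. Phys. 103 (2001), 841.
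\bibitem{Dy} F. J. Dyson, Ground-state energy of a hard-sphere gas, Phys. Rev. 106 (1957), 20.
\bibitem{EL} E. Eisenberg, E. H. Lieb, Polarization of interacting bosons with spin, Phys. Rev. Lett. 89 (2002), 220403.
\bibitem{Esry} B. D. Esry, C. H. Greene, J. P. Burke, J. L. Bohn, Hartree-Fock theory for double condensates, Phys. Rev. Lett. 78 (1997), 3594.
\bibitem{FS1} S. Fournais, J. P. Solovej, The energy of dilute Bose gases, Ann. of Math. 192 (2020), 893.
\bibitem{FS2} S. Fournais, J. P. Solovej, The energy of dilute Bose gases II: the general case, Invent. Math. 232 (2023), 863.
\bibitem{GM} M. Goldman, B. Merlet, Phase segregation for binary mixtures of Bose-Einstein condensates, SIAM J. Math. Anal. 49 (2017), 1947.
\bibitem{HS} T.-L. Ho, V. B. Shenoy, Binary mixtures of Bose condensates of alkali atoms, Phys. Rev. Lett. 77 (1996), 3276.
\bibitem{Le} M. Lewin, Geometric methods for nonlinear many-body quantum systems, J. Funct. Anal. 260 (2011), 3535.
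\bibitem{LS} E. H. Lieb, R. Seiringer, Proof of Bose-Einstein condensation for dilute trapped gases, Phys. Rev. Lett. 88 (2002), 170409.
\bibitem{LSS} E. H. Lieb, R. Seiringer, J. P. Solovej, Ground-state energy of the low-density Fermi gas, Phys. Rev. A 71 (2005), 053605.
\bibitem{LSSY} E. H. Lieb, R. Seiringer, J. P. Solovej, J. Yngvason, \emph{The Mathematics of the Bose Gas and its Condensation}, Birkh\"auser, 2005.
\bibitem{LSY} E. H. Lieb, R. Seiringer, J. Yngvason, Justification of c-number substitutions in bosonic Hamiltonians, Phys. Rev. Lett. 94 (2005), 080401.
\bibitem{LY} E. H. Lieb, J. Yngvason, Ground state energy of the low density Bose gas, Phys. Rev. Lett. 80 (1998), 2504.
\bibitem{MNO} A. Michelangeli, P. T. Nam, A. Olgiati, Ground state energy of mixture of Bose gases, Rev. Math. Phys. 31 (2019), 1950005.
\bibitem{Ol} M. Olivieri, A Lee-Huang-Yang type expansion for the thermodynamic energy density of a dilute mixture of Bose gases, arXiv:2505.15976.
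\bibitem{PPW} S. B. Papp, J. M. Pino, C. E. Wieman, Tunable miscibility in a dual-species Bose-Einstein condensate, Phys. Rev. Lett. 101 (2008), 040402.
\bibitem{Ru1} D. Ruelle, \emph{Statistical Mechanics: Rigorous Results}, Benjamin, 1969.
\bibitem{Ru2} D. Ruelle, Existence of a phase transition in a continuous classical system, Phys. Rev. Lett. 27 (1971), 1040.
\bibitem{Tim} E. Timmermans, Phase separation of Bose-Einstein condensates, Phys. Rev. Lett. 81 (1998), 5718.
\bibitem{Wi} K.-O. Widman, H\"older continuity of solutions of elliptic systems, Manuscripta Math. 5 (1971), 299.
\bibitem{YY} H.-T. Yau, J. Yin, The second order upper bound for the ground energy of a Bose gas, J. Stat. Phys. 136 (2009), 453.
\end{thebibliography}

\end{document}
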